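\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{clm}{Claim}
\newtheorem{rmk}{Remark}

\title{Ledger Allocation: The Power of Two Choices Survives Reinsertions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A stable hash table must balance keys among bins without moving them. Keys are inserted, deleted, and reinserted, and a returning key brings back its old hash values. With $m$ keys and $n$ bins, the known two-choice strategies for this setting all have an additive term of at least $\sqrt{m/n}$ in their load bounds, as one-choice hashing does. Bansal and Kuszmaul proved that, already on four bins, a polynomial additive term is unavoidable for strategies that ignore the identities of keys.

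This paper introduces ledger allocation, a strategy that uses those identities to recover the power of two choices. For every fixed sequence of insertions, deletions, and reinsertions, of any length, the maximum load at any given time is $m/n+O(\log^8 m)$ with high probability in $m$. As a consequence, a stable table with two bins per key and average bin load $h$ can keep its backyard small using only $\polylog h$ spare positions per bin, where Iceberg hashing uses $\Theta(\sqrt{h\log h})$. This is optimal up to a polylogarithmic factor.

The main tool is a deterministic conservation argument, the Ledger Lemma, which prevents the dependencies created by reinsertions from accumulating. Our results concern which placements are possible online. The strategy is not computationally efficient.
\end{abstract}

\section{Introduction}

Offering each key two random bins instead of one is among the most widely reused ideas in hashing. In 1994, Azar, Broder, Karlin, and Upfal~\cite{ABKU} showed that if each of $n$ balls takes the emptier of two random bins out of $n$, then the fullest bin receives $O(\log\log n)$ balls. In 2000, Berenbrink, Czumaj, Steger, and V\"ocking~\cite{BCSV} settled the heavily loaded case. With $m$ balls and average load $h=m/n$, the maximum load is $h+O(\log\log n)$, however large $h$ may be. The excess over $h$ is called the \defn{overload}, and in a hash table it is wasted space. With one choice it grows like $\sqrt h$.

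A hash table asks for three things that these theorems do not provide:
\begin{itemize}[noitemsep]
\item \textbf{Deletions:} balls leave in an arbitrary order.
\item \textbf{Reinsertions:} a ball that returns has the same two choices as before.
\item \textbf{Stability:} a ball stays in its bin for as long as it is present.
\end{itemize}
Reinsertions cause the main difficulty. A returning ball has already influenced the placement of other balls, so its choices are no longer independent of the state of the table.

Cole et al.~\cite{Cole} and V\"ocking~\cite{Vocking} handled all three requirements with maximum load $O(h+\log\log n)$, losing a constant factor in $h$. The Iceberg Lemma of Bender, Conway, Farach-Colton, Kuszmaul, and Tagliavini~\cite{Iceberg} removes that factor. It shows that with one choice, and bins of capacity $h+\Theta(\sqrt{h\log h})$, only a tiny fraction of the balls overflow into a backyard. The lemma underlies Iceberg hashing, tiny pointers~\cite{Tiny}, and low-associativity paging~\cite{Paging}. Its square-root term is what determines how large bins must be to reach a given load factor.

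Can a second choice remove the square root, as it does when there are only insertions? Bansal and Kuszmaul~\cite{BK} gave strong evidence that it cannot. They showed that the greedy rule fails under deletions, and they found another rule with overload $O(\log m)$ when deleted balls never return. For the case where balls do return, they proved that every \emph{ID-oblivious} strategy can be forced to overload $m^{\Omega(1)}$ on four bins within $\poly m$ operations. Their theorem leaves open what a strategy can do if it recognizes the balls. To our knowledge, no such strategy was known to achieve overload $o(\sqrt h)$.

\paragraph{This paper: ledger allocation.}
We show that polylogarithmic overload is achievable with deletions, reinsertions, and stability together, for all values of $m$ and $n$.

\subsection{The guarantees of ledger allocation}

\paragraph{The model.}
Each ball $x$ has two choices $f_1(x),f_2(x)\in[n]$. All choices are independent, uniform, and fixed forever.\footnote{This covers the variant in which the choices are a uniform ordered pair of distinct bins. When a ball first appears, replace its second choice by its first with probability $1/n$.} An oblivious adversary fixes a sequence of insertions and deletions in which at most $m\ge n$ balls are present at once. A strategy sees the operations one at a time, learns the choices of a ball when it is inserted, and must then place it in one of them. The strategy may flip coins. It may not move balls.

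\paragraph{Polylogarithmic overload.}
For every $\delta\in(0,1/2]$ we give a strategy such that, at any given time, any given bin has load at most
\[
\frac mn+O\!\left(\log^8\frac{h}{\delta}\right)
\]
with probability at least $1-\delta$ (Theorem~\ref{thm:main}). Taking $\delta=1/\poly m$ bounds the maximum load by $m/n+O(\log^8m)$. The guarantee does not depend on the number of earlier operations. In particular, the polynomial lower bound of~\cite{BK} does not extend to general strategies.

\paragraph{Nearly optimal slack for stable hashing.}
Taking $\delta=1/\poly h$ leads to a two-choice version of the Iceberg Lemma, with bins of capacity $h+O(\log^8h)$ (Theorem~\ref{thm:iceberg}). Thus load factor $1-\alpha$ can be reached with bins of size $\alpha^{-1}\polylog\alpha^{-1}$, in place of $\Theta(\alpha^{-2}\log\alpha^{-1})$. Size $\Omega(\alpha^{-1})$ is necessary.

\paragraph{Our technique for reinsertions: a conserved ledger.}
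A ball creates an imbalance, since it cannot be spread over all the bins. We cancel this imbalance by slightly biasing later balls. When those balls leave, their biases must be handed on to others. The danger is that the adversary arranges the handovers so that the biases concentrate, until they exceed what a choice between two bins can express.

We prevent this by backing each bias with a share of one fixed probability space. The bias is the mean of a fixed random vector over that share. Shares are merged and divided, but never created or destroyed. The biases cancel because the whole space has mean zero. They stay small because of a concentration inequality, which applies to a share regardless of how it was produced.

\paragraph{Our technique for two choices: cancelling errors of every order.}
A ball can express a bias only through its own two bins, and this creates a new, smaller imbalance. We feed that imbalance to the ledger as well, and repeat for logarithmically many rounds. The resulting biases are polynomials in the random choices, with coefficients that depend only on the sequence of operations. We can therefore analyze them without ever treating a returning ball as fresh.

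\begin{rmk}
Ledger allocation remembers the history of operations and manipulates objects of at least exponential size. It determines, up to polylogarithmic factors, how much slack stable placement requires, but it does not give a constant-time hash table. We have not optimized the exponent $8$.
\end{rmk}

\subsection{Paper Outline}

\begin{itemize}[leftmargin=*,noitemsep]
\item Section~\ref{sec:ledger} states and proves the Ledger Lemma.
\item Section~\ref{sec:arrays} extends it to the coefficient arrays of polynomials.
\item Section~\ref{sec:strategy} defines the allocation strategy.
\item Section~\ref{sec:prob} bounds the moments of its polynomials and proves the main theorem.
\item Section~\ref{sec:iceberg} applies the theorem to stable hash tables.
\item Section~\ref{sec:related} discusses related work and the sources of our tools.
\end{itemize}
Throughout, $\log$ has base $2$, and $|v|$ denotes the Euclidean norm of a vector or array. Until Section~\ref{sec:iceberg}, hidden constants are absolute unless stated otherwise.

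\section{Ledger Lemma}\label{sec:ledger}

We first isolate the effect of reinsertions in a deterministic game that has no bins.

\paragraph{The \textsc{Ledger Game}.}
The game has a finite universe $U$ of balls, a dimension $d$, and $m$ slots that start empty. In step $t$, an adversary picks a slot, evicts its occupant if it has one, and puts into it a ball $x_t$ that is not in any slot. The adversary also names a \defn{charge} $\beta_t\in\R^d$ with $|\beta_t|\le1$. Step $t$ is \defn{live} until this occupant is evicted.

A \defn{sheet} is a function $\gamma:U\to\R^d$, viewed as a table with one row per ball. We write $x\odot\beta$ for the sheet with $\beta$ in row $x$ and zeros elsewhere. The player answers step $t$ with a sheet $\gamma_t$, which it cannot later change. The \defn{balance} is
\[
\sum_{t\text{ live}}(x_t\odot\beta_t+\gamma_t).
\]
The player wants the answers and the balance to be small. For a parameter $p$, we measure sheets by
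\[
\|\gamma\|_\circ=\max\left\{\frac{\max_y|\gamma(y)|}{p},\ \frac{|\gamma|}{\sqrt p}\right\}.
\]

\begin{lem}[Ledger Lemma]\label{lem:ledger}
Let $0<p\le10^{-4}$ and $L\ge\ln(3+pm)$. There is a deterministic player that guarantees the following at all times.
\begin{enumerate}[label=(\alph*),noitemsep]
\item Every answer satisfies $\|\gamma_t\|_\circ=O(\sqrt L)$.
\item The balance has $\|\cdot\|_\circ$-norm $O(L^{3/2}/p)$.
\item An entry of $\gamma_t$ is nonzero only if the same entry of $x_s\odot\beta_s$ is nonzero for some $s\le t$.
\end{enumerate}
\end{lem}

\paragraph{A simple example.}
Suppose that $d=1$ and every charge is $1$. Answering with zeros lets the Euclidean norm of the balance reach $\sqrt m$. Answering with $-x_t\odot1$ keeps the balance at zero, but then the answers are as large as the charges. The lemma keeps the Euclidean norm of the balance at $O(L^{3/2}/\sqrt p)$ using answers of Euclidean norm $O(\sqrt{pL})$. For a suitable $p=1/\polylog m$, the first quantity is polylogarithmic and the second is much smaller than $1$.

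\subsection*{Proving the Ledger Lemma}

\paragraph{Notation.}
Set $\eps=10^{-4}$, and let $Q$ be the uniform distribution on $\{\pm1\}^d$. Let $P$ be the law of independent variables $(B_y,g_y)_{y\in U}$, where $B_y$ is Bernoulli with mean $p$ and $g_y\sim Q$. All measures below are nonnegative measures on the finite sample space of $P$, and inequalities between them are pointwise. We abbreviate $\nu(\{B_y=1\})$ to $\nu(B_y)$, and write $B_V=(B_y)_{y\in V}$.

The \defn{value} of a measure $\nu$ is the sheet
\[
\val(\nu)(y)=4\int B_yg_y\,d\nu .
\]
Value is linear, and $\val(P)=0$. We call $\nu$ \defn{capped at} $y$ if $\nu(B_y)\le12p\cdot\mass(\nu)$, and \defn{capped} if this holds for every $y$. A \defn{source} is a capped probability measure $\mu\le e^LP$.

The first claim shows that a bound on density, together with the caps, forces a small value.

\begin{clm}\label{clm:value}
Let $V\subseteq U$, and let $P'$ be either $P$, or $P$ conditioned on $B_x=1$ for some $x\notin V$. Suppose that $\nu\le e^LP'$, that $\mass(\nu)\le1$, and that $\nu(B_y)\le12p$ for all $y\in V$. Then the rows of $\val(\nu)$ indexed by $V$ form a sheet of $\|\cdot\|_\circ$-norm $O(\sqrt L)$.
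\end{clm}
\begin{proof}
Let $v$ be a sheet supported on $V$ with $|v|=1$. Put $Y=\sum_yB_y\langle g_y,v(y)\rangle$, $\sigma^2=\sum_yB_y|v(y)|^2$, and $a=\sqrt{2L}\ge1$. Hoeffding's inequality gives
\[
\E_{P'}[(Y-a\sigma)_+\mid B_U]\le\sigma\int_a^\infty e^{-s^2/2}\,ds\le\sigma e^{-L}.
\]
Hence $\int Y\,d\nu\le a\int\sigma\,d\nu+\E_{P'}\sigma$. By Cauchy--Schwarz this is at most $a\sqrt{12p}+\sqrt p$. If $v$ has only one nonzero row $y$, then $\sigma=B_y$ and the bound improves to $12ap+p$. Maximizing over $v$ bounds both terms of the norm.
\end{proof}

\paragraph{Few balls are bad for a source.}
Fix a source $\mu$. Call $y$ \defn{hot} if $\mu(B_y)>2p$, and let $H$ be the set of hot balls. For $x\notin H$, let $\mu_x=B_x\mu/p$. For a set $X\subseteq U\setminus H$ containing $x$, let $\Delta_x(X)$ be the $\ell_1$ distance between two measures: the marginal of $\mu_x$ on $(B_{U\setminus X},g_x)$, and the product of the $\mu$-law of $B_{U\setminus X}$ with $Q$.

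A ball $x$ is \defn{bad} if it is hot or if $\E_X\Delta_x(X)>\eps$, where $X$ is uniform among the subsets of $U\setminus H$ that contain $x$. Otherwise it is \defn{good}.

\begin{clm}\label{clm:bad}
At most $R=\lceil(6+18/\eps^2)L/p\rceil$ balls are bad for $\mu$.
\end{clm}
\begin{proof}
The relative entropy $D(\mu\|P)$, in nats, is at most $L$. We use two standard facts. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. Also, $D(a\|b)\ge\sum(\sqrt a-\sqrt b)^2$ for probability measures $a,b$.

The marginal on $B_y$ of a hot ball has relative entropy at least $(\sqrt{2p}-\sqrt p)^2>p/6$. Thus $|H|\le6L/p$.

Let $D_x(X)$ be the relative entropy of the $\mu$-law of $(B_{U\setminus X},B_x,g_x)$ with respect to the product of the $\mu$-law of $B_{U\setminus X}$ and the $P$-law of $(B_x,g_x)$. The chain rule and the first fact, applied conditionally on $B_{U\setminus X}$, give $\sum_{x\in X}D_x(X)\le L$. Averaging over all $X\subseteq U\setminus H$ gives
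\[
\sum_{x\notin H}\E_{X\ni x}D_x(X)\le2L .
\]
Now sum the inequality $|a-b|\le2\sqrt b\,|\sqrt a-\sqrt b|+(\sqrt a-\sqrt b)^2$ over the outcomes with $B_x=1$, which have reference mass $p$. By Cauchy--Schwarz and the second fact,
\[
\Delta_x(X)\le2\sqrt{D_x(X)/p}+D_x(X)/p .
\]
By concavity, a ball $x\notin H$ with $\E_{X\ni x}D_x(X)\le\eps^2p/9$ is good. At most $18L/(\eps^2p)$ balls violate this condition.
\end{proof}

\paragraph{Issuing notes.}
A \defn{note} for $x$ with \defn{face value} $\beta$, where $|\beta|\le4$, is a probability measure $\nu$ that is capped at every $y\ne x$ and satisfies
\[
\|\val(\nu)-x\odot\beta\|_\circ\le C_1\sqrt L .
\]
Here $C_1$ is a sufficiently large absolute constant. A \defn{kit} for $x$ is a measure that, for every $\beta$ with $|\beta|\le1$, can be written as a sum of two notes for $x$, the first having face value $\beta$. A kit can therefore be prepared before the charge is known.

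\begin{clm}\label{clm:kit}
There is a number $M=O(L/p)$, with $M\ge\max\{9R,1/p\}$, for which the following holds. Given any source $\mu$ and any set $N$ of at most $R$ good balls, there are kits $\kappa_x$ for $x\in N$ such that $\sum_x\kappa_x\le\frac M4\mu$, and each $\kappa_x$ has the same marginal on $B_H$ as $2\mu$.
\end{clm}
\begin{proof}
Fix $x\in N$. We trim $\mu_x$ three times.

The first trim secures the caps outside $H$. For $Y\subseteq U\setminus(H\cup\{x\})$, let $E_Y$ be the event that $B_y=1$ for some $y\in Y$. Each outcome in $E_Y$ lies in $E_{Y\setminus X}$ with probability at least $1/2$ over $X$, and $E_{Y\setminus X}$ is determined by $B_{U\setminus X}$. Since $x$ is good, every $Y$ with $|Y|\le\lceil\eps/p\rceil\le2\eps/p$ satisfies
\begin{equation}\label{eq:trim}
\mu_x(E_Y)\le2\E_X\mu_x(E_{Y\setminus X})\le2\bigl(\mu(E_Y)+\eps\bigr)\le2(2p|Y|+\eps)\le10\eps .
\end{equation}
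Start with $Y=\emptyset$. While some $y\notin H\cup\{x\}$ has $\mu_x(\{B_y=1\}\setminus E_Y)>10p$, add it to $Y$. By~\eqref{eq:trim}, this stops before $|Y|$ reaches $\lceil\eps/p\rceil$. Delete $E_Y$ from $\mu_x$. This loses mass at most $10\eps$.

The second trim lets the kits coexist. Choose $\Lambda=O(L)$ with $e^{L+pR}2^{-\Lambda}\le\eps$, and delete the event $\sum_{y\in N}B_y>\Lambda+1$. Since $\mu_x\le e^LP(\cdot\mid B_x=1)$, Markov's inequality bounds the lost mass by $e^L(1+p)^R2^{-\Lambda}\le\eps$.

For the third trim, let $\mu_H$ be the $\mu$-law of $B_H$. On each value of $(B_H,g_x)$ whose remaining mass exceeds its mass under $\mu_H\otimes Q$, scale down until the two agree. Call the result $\rho$. The original marginal of $\mu_x$ on $(B_H,g_x)$ was within $\eps$ of $\mu_H\otimes Q$, because $x$ is good. So $\rho$ has mass at least $1-12\eps$, and its marginal on $(B_H,g_x)$ is at most $\mu_H\otimes Q$.

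For a function $\phi:\{\pm1\}^d\to[0,1]$, let $r_\phi\in[0,1]$ be the density, with respect to $\mu_H$, of the $B_H$-marginal of $\phi(g_x)\rho$. Define
\[
\nu_\phi=\phi(g_x)\rho+\bigl(1-r_\phi(B_H)\bigr)\mu .
\]
Its marginal on $B_H$ is exactly $\mu_H$, so it is a probability measure capped at every hot ball. For $y\notin H\cup\{x\}$ we have $\nu_\phi(B_y)\le10p+2p$. Apply Claim~\ref{clm:value} to the first summand with $V=U\setminus\{x\}$, and to the second with $V=U$. This shows that $\nu_\phi$ is a note with face value
\[
\beta_\phi=4\int\phi(g_x)g_x\,d\rho .
\]
We have $|\beta_\phi|\le4$ because the $g_x$-marginal of $\rho$ is at most $Q$.

The set of all $\beta_\phi$ is compact and convex. For a unit vector $v$, Khintchine's inequality gives $\E_Q|\langle g,v\rangle|\ge1/\sqrt3$. By symmetry and Cauchy--Schwarz,
\[
\max_\phi\langle\beta_\phi,v\rangle=4\int\langle g_x,v\rangle_+\,d\rho\ge4\left(\frac1{2\sqrt3}-\sqrt{12\eps}\right)>1 .
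\]
Hence the set contains the unit ball.

The measure $\kappa_x=\nu_\phi+\nu_{1-\phi}$ does not depend on $\phi$, so it is a kit, and it has the required marginal. Finally, $\kappa_x\le\rho+2\mu$. The second trim therefore gives $\sum_x\kappa_x\le(2R+(\Lambda+1)/p)\mu$, and we may take $M=12(R+(\Lambda+1)/p)$.
\end{proof}

\paragraph{Maintaining the ledger.}
The adversary may insert a bad ball, so we set a kit aside for each ball before it becomes bad. The player divides the fixed measure $(m+3M)P$ into the following parts.
\begin{itemize}[noitemsep]
\item \textbf{Slots.} An empty slot holds a copy of $P$. An occupied slot holds a note for its ball.
\item \textbf{Pools.} There is an \defn{active pool} of mass $M$, and there is a \defn{spare pool}. Both are capped.
\item \textbf{Accounts.} At most $3R$ balls have open accounts, and these include all balls that are bad for the normalized active pool. An account holds a kit for its owner and at most one extra note for its owner. One note of the kit may be on loan to the owner's slot.
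\end{itemize}
The accounts have total mass at most $9R\le M$, so the spare pool has mass at least $M$. Since $(m+3M)/M\le e^L$, each pool is a multiple of a source. Initially the pools are $MP$ and $2MP$, and there are no accounts, since no ball is bad for $P$.

Suppose that step $t$ begins with active pool $M\mu$. The player proceeds as follows.
\begin{enumerate}[noitemsep]
\item Open accounts for $x_t$ and for the evicted ball, if they have none. Obtain their kits from Claim~\ref{clm:kit} applied to $\mu$, and subtract the kits from the active pool.
\item Move the note in the chosen slot to the account of the evicted ball. If the slot was empty, move its copy of $P$ to the spare pool.
\item Split the kit of $x_t$, and lend the slot a note $\nu$ with face value $\beta_t$. Answer $\gamma_t=\val(\nu)-x_t\odot\beta_t$.
\item Simultaneously close all accounts whose owners are neither bad for $\mu$ nor hot for the normalized spare pool. Pour their contents into the spare pool. Notes on loan stay in their slots.
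\item Let $\mu'$ be the normalized spare pool. Open accounts for the balls that are bad for $\mu'$ and have none, by applying Claim~\ref{clm:kit} to $\mu$ again and subtracting the kits from the active pool.
\item Withdraw $M\mu'$ from the spare pool as the new active pool. Pour what remains of the old active pool into the spare pool.
\end{enumerate}

\begin{clm}\label{clm:invariant}
This procedure is well defined and preserves the stated division.
\end{clm}
\begin{proof}
Every ball that is bad for $\mu$ keeps its account throughout the step. So Claim~\ref{clm:kit} is applied only to good balls, at most $R$ at a time.

An account receives an extra note only when its owner is evicted with a note issued before the account was opened. This happens at most once while the account stays open. Every later eviction returns a loan and restores the kit. In particular, the kit of $x_t$ is whole in item~3.

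Item~4 keeps the spare pool capped. If the account of $y$ is not being closed, then everything poured in is capped at $y$. If it is being closed, then $y$ was not hot, so the pool was below its cap at $y$ by at least $10pM\ge10$. The account of $y$ adds mass at most $3$, and the other accounts are capped at $y$. Thus $\mu'$ is a source.

What remains of the old active pool lies between $\frac M2\mu$ and $M\mu$. Its marginal on $B_H$ is proportional to that of $\mu$, so it is capped at the hot balls of $\mu$. For any other $y$, its mass on $B_y=1$ is at most $2pM$, which is at most $4p$ times its total mass. Hence item~6 leaves both pools capped.

Each remaining account belongs to a ball that is bad for $\mu$, was hot in item~4, or is bad for $\mu'$. By Claim~\ref{clm:bad} there are at most $3R$ of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ledger}]
Property (a) follows from the definition of a note.

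The balance is the total value of the slots. Since $\val(P)=0$, it is the negative of the total value of the pools and accounts. By Claim~\ref{clm:value}, the pools contribute norm $O(M\sqrt L)$. The accounts hold at most $9R$ notes, which contribute $O(R\sqrt L)$ apart from their face values. The face values occupy at most $3R$ rows, each of Euclidean norm at most $12$, so they contribute $O(1/p+\sqrt{R/p})$. This proves (b).

To obtain (c), run one copy of the player for each sign table $\sigma\in\{\pm1\}^{U\times[d]}$. Give that copy the charges $\sigma(x_t)\beta_t$, multiply its answers by $\sigma$, and average over $\sigma$. All products here are entrywise. The norm is convex and invariant under sign changes, so (a) and (b) persist. If an entry has not yet been charged, then two copies that differ only in that sign have received identical inputs. Their contributions to the entry cancel.
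\end{proof}

\section{Extending the Ledger to Polynomials}\label{sec:arrays}

For now, fix an upper bound $T$ on the number of operations. We name balls in order of first appearance, so that $U=[T]$.

An \defn{array of order $k$} is a function $\gamma:U^k\times\{0,\dots,T\}\to\R$. Its first argument is a \defn{word} of $k$ balls, and its second is a \defn{tag}. We write $\gamma(w)$ for the vector of entries with word $w$. If $\beta$ has order $k-1$, then $x\odot_i\beta$ is the array of order $k$ obtained by inserting the letter $x$ at position $i$ of every word. Conversely, $\partial_{i,x}\gamma$ keeps the words of $\gamma$ that have $x$ at position $i$, and deletes that letter.

\paragraph{A norm for arrays.}
A \defn{sample} is a random subset of $U$ that contains each ball independently with probability $p$. Let $\vec S=(S_1,\dots,S_k)$ consist of independent samples. A \defn{representation} of $\gamma$ is a family of arrays $\gamma^{\vec S}$, each supported on words in $S_1\times\dots\times S_k$, with $\E\gamma^{\vec S}=\gamma$. Define the norm
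\[
\|\gamma\|=\min_{\text{representations}}\ \max_{\vec S}|\gamma^{\vec S}| .
\]
For $k=0$ it is the Euclidean norm.

\begin{lem}\label{lem:norm}
Let $\gamma$ be an array of order $k$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item Setting entries of $\gamma$ to zero does not increase $\|\gamma\|$.
\item $\|\partial_{i,x}\gamma\|\le p\|\gamma\|$.
\item For every $I\subseteq[k]$ and $z\in U^I$, we have $\sum_{w:\,w_I=z}|\gamma(w)|^2\le p^{k+|I|}\|\gamma\|^2$.
\item Every sheet $\eta$ with $\|\eta\|_\circ\le1$ equals $\E\eta^S$, where $S$ is a sample, $\eta^S$ is supported on the rows in $S$, and $|\eta^S|\le4$.
\end{enumerate}
\end{lem}
\begin{proof}
Take an optimal representation. For (a), set the same entries to zero in every $\gamma^{\vec S}$. For (b), average $\partial_{i,x}\gamma^{\vec S}$ over $S_i$, and note that it vanishes unless $x\in S_i$.

For (c), Cauchy--Schwarz gives $|\gamma(w)|^2\le p^k\E|\gamma^{\vec S}(w)|^2$. The sum of $|\gamma^{\vec S}(w)|^2$ over words with $w_I=z$ is at most $\|\gamma\|^2$, and it vanishes outside an event of probability $p^{|I|}$.

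For (d), call $S$ light if $\sum_{y\in S}|\eta(y)|^2\le4p^2$. Conditioned on $y\in S$, this sum has mean at most $2p^2$, so $S$ is light with probability at least $1/2$. Set
\[
\eta^S(y)=\eta(y)\,\frac{\mathbf 1[y\in S,\ S\text{ light}]}{\Pr[y\in S,\ S\text{ light}]} .
\]
Then $\E\eta^S=\eta$ and $|\eta^S|\le(2/p)\cdot2p=4$.
\end{proof}

\begin{lem}\label{lem:arrays}
There is $\lambda=C_2\sqrt L$, with $C_2\ge1$ an absolute constant, for which the following holds. Fix $1\le i\le k$, and suppose that the charges $\beta_t$ are arrays of order $k-1$ with $\|\beta_t\|\le1$. Then a deterministic player can answer with arrays $\gamma_t$ of order $k$ such that, at all times,
\[
\|\gamma_t\|\le\lambda
\qquad\text{and}\qquad
\Bigl\|\sum_{t\text{ live}}(x_t\odot_i\beta_t+\gamma_t)\Bigr\|\le\frac{\lambda L}{p}.
\]
The support of $\gamma_t$ lies in the union of the supports of $x_s\odot_i\beta_s$ for $s\le t$. Moreover, the charges alone satisfy
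\begin{equation}\label{eq:trivial}
\Bigl\|\sum_{t\text{ live}}x_t\odot_i\beta_t\Bigr\|\le\frac{4\sqrt{1+pm}}{p}.
\end{equation}
\end{lem}
\begin{proof}
When $\beta_t$ arrives, choose an optimal representation whose members vanish wherever $\beta_t$ does. For each $\vec S=(S_1,\dots,S_{k-1})$, play a separate \textsc{Ledger Game} with charges $\beta_t^{\vec S}$. In this game, $\R^d$ is the space of arrays supported on $S_1\times\dots\times S_{k-1}$. View each answer as an array of order $k$ by placing the row index at position $i$, and let $\gamma_t$ be the average of the answers over $\vec S$.

Apply Lemma~\ref{lem:norm}(d) to the answer in each game, using the new sample at position $i$. This represents $\gamma_t$ by arrays of Euclidean norm $O(\sqrt L)$. Doing the same to the balance of each game gives the second bound. The support condition follows from Lemma~\ref{lem:ledger}(c).

For~\eqref{eq:trivial}, the live balls are distinct. So the sheet $\sum_{t\text{ live}}x_t\odot\beta_t^{\vec S}$ has $\|\cdot\|_\circ$-norm at most $\max\{1/p,\sqrt{m/p}\}$, and Lemma~\ref{lem:norm}(d) applies again.
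\end{proof}

\section{Ledger Allocation}\label{sec:strategy}

We now define the strategy. Its parameters are
\[
L=\lceil\log(h/\delta)\rceil+2,\qquad q=2L,\qquad\theta=\frac1{12\lambda},\qquad p=\frac1n\left(\frac{\theta}{C_3L^3}\right)^2,
\]
where $C_3$ is a sufficiently large absolute constant. Then $np=\Theta(L^{-7})$. We also have $p\le10^{-4}$, $3np\le1$, $Lp\le\theta$, and $L\ge\ln(3+pm)$.

\paragraph{From operations to slots.}
When a ball is deleted, we leave it in its slot and keep counting it toward the load of its bin. If it is reinserted while still in that slot, we return it to the same bin. Every other insertion is a step of the game. It takes the first slot that is empty or holds a deleted ball, and the evicted ball stops being counted. Such a slot exists because at most $m$ balls are ever present.

The sequence of steps depends only on the sequence of operations. The true load of a bin is at most the number of live steps assigned to it, so it suffices to bound that number.

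\paragraph{Expressing a bias with two choices.}
Let $e_1,\dots,e_n$ be the standard basis of $\R^n$, let $\mathbf 1$ be the all-ones vector, and let $u=\mathbf 1/n$. For a ball $x$ with choices $a=f_1(x)$ and $b=f_2(x)$, define
\[
A_x=\tfrac12(e_a+e_b)\mathbf 1^{\mathsf T}+\tfrac n2(e_a-e_b)(e_a-e_b)^{\mathsf T},\qquad Z_x=A_x-I .
\]
If the entries of $v$ sum to zero, then
\begin{equation}\label{eq:rule}
A_x(u+v)=\pi e_a+(1-\pi)e_b,\qquad\text{where }\pi=\tfrac12+\tfrac n2(v_a-v_b).
\end{equation}
This is the linear choice rule of Bansal and Kuszmaul~\cite{BK}, written as a matrix. Their strategy reads $v$ from the current loads. Ours will read it from the ledger.

Since $\E[(e_a-e_b)(e_a-e_b)^{\mathsf T}]=\frac2n(I-u\mathbf 1^{\mathsf T})$, we have $\E Z_x=0$. Also $\mathbf 1^{\mathsf T}Z_x=0$.

\paragraph{Evaluating an array.}
Let $z_{x,0}=Z_xu$, and let $z_{x,s}=e_{f_1(x)}-e_{f_2(x)}$ for tags $s\ge1$. Each of these vectors has mean zero, and its entries sum to zero. Let $r_0=1$. For $s\ge1$, let $r_s$ be the rounding error of step $s$, defined below (or zero if there is no such step). For an array of order $k\ge1$, set
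\[
F_s(\gamma)=\sum_{w=(y_1,\dots,y_k)}\gamma(w,s)\,Z_{y_1}\cdots Z_{y_{k-1}}z_{y_k,s},\qquad\ev(\gamma)=\sum_sr_sF_s(\gamma).
\]
The entries of $\ev(\gamma)\in\R^n$ sum to zero, and $\ev(x\odot_1\gamma)=Z_x\ev(\gamma)$.

We also use formal sums $\gamma=\sum_{k\ge1}\gamma_k$ of arrays of different orders. We extend $\ev$ and $\odot_1$ to them linearly, and put $\|\gamma\|_\theta=\sum_k\theta^k\|\gamma_k\|$.

Let $\xi_t$ be the array of order one that equals $1$ at $(x_t,0)$ and $(x_t,t)$ and is zero elsewhere. It records the two imbalances that step $t$ creates on its own: one from the ball's choices, and one from rounding. Applying a bias $\ev(c_t)$ to this ball adds $\ev(c_t+x_t\odot_1c_t)$. The next lemma chooses the biases so that the total nearly cancels.

\begin{lem}\label{lem:cascade}
At each step $t$, using only the steps so far, one can deterministically choose a sum $c_t$ of arrays of orders $1,\dots,L$ with the following properties.
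\begin{enumerate}[label=(\alph*)]
\item Every word in the support of $c_t$ consists of distinct, previously inserted balls other than $x_t$. Every tag in its support is less than $t$.
\item $\|c_t\|_\theta\le1/4$.
\item At all times, $\Xi=\sum_{t\text{ live}}(\xi_t+c_t+x_t\odot_1c_t)$ satisfies $\|\Xi\|_\theta\le L/p$.
\end{enumerate}
\end{lem}
\begin{proof}
A \defn{stream} of order $j$ and size $N$ is a sequence of the form
\[
\zeta_t=\sum_{1\le i\le k\le j}x_t\odot_i\beta_t^{k,i},
\]
where $\|\beta_t^{k,i}\|\le N_{k,i}$ for constants known in advance that satisfy $\sum_{k,i}\theta^kN_{k,i}\le N$. The sequence $\zeta_t^{(1)}=\xi_t$ is a stream of order $1$ and size $\sqrt2\,\theta$.

For $j=1,\dots,L$, we process the stream $\zeta^{(j)}$, of order $j$ and some size $N$, as follows. Apply Lemma~\ref{lem:arrays} separately to each pair $(k,i)$, scaled by $N_{k,i}$, and let $\gamma_t^{(j)}$ be the sum of the answers. Its part of order $k$ has norm at most $\Gamma_k=\lambda\sum_iN_{k,i}$. Therefore
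\begin{equation}\label{eq:round}
\|\gamma_t^{(j)}\|_\theta\le\sum_k\theta^k\Gamma_k\le\lambda N,\qquad
\Bigl\|\sum_{t\text{ live}}(\zeta_t^{(j)}+\gamma_t^{(j)})\Bigr\|_\theta\le\frac{\lambda NL}{p}.
\end{equation}
Write $\gamma_t^{(j)}=c_t^{(j)}+o_t^{(j)}$, where $o_t^{(j)}$ consists of the entries whose words contain $x_t$. Define
\[
\zeta_t^{(j+1)}=x_t\odot_1c_t^{(j)}-o_t^{(j)} .
\]
All $L$ rounds can be carried out, in order, when step $t$ arrives.

By induction on $j$, every entry $(w,s)$ used at step $t$ has three properties. The letters of $w$ are distinct and lie among $x_1,\dots,x_t$; we have $s\le t$; and if $s\ge1$, then $w$ ends with $x_s$. Indeed, Lemma~\ref{lem:arrays} introduces no new entries, and we prepend $x_t$ only to words that avoid it. Setting $c_t=\sum_{j\le L}c_t^{(j)}$ gives (a), because an entry with tag $t$ contains $x_t$.

Since letters are distinct, the order-$k$ part $o$ of $o_t^{(j)}$ equals $\sum_{i\le k}x_t\odot_i\partial_{i,x_t}o$. By Lemma~\ref{lem:norm}(a,b), each $\partial_{i,x_t}o$ has norm at most $p\Gamma_k$, and the order-$k$ part of $c_t^{(j)}$ has norm at most $\Gamma_k$. So $\zeta^{(j+1)}$ is a stream of order $j+1$ and size
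\[
(\theta+jp)\sum_k\theta^k\Gamma_k\le2\theta\lambda N\le N/2 .
\]
The sizes thus sum to at most $2\sqrt2\,\theta<1/(4\lambda)$. With~\eqref{eq:round}, this proves (b).

Finally, the definitions telescope:
\[
\xi_t+c_t+x_t\odot_1c_t=\sum_{j=1}^L\bigl(\zeta_t^{(j)}+\gamma_t^{(j)}\bigr)+\zeta_t^{(L+1)} .
\]
Sum this over the live steps. By~\eqref{eq:round}, the first term contributes at most $L/(4p)$. By~\eqref{eq:trivial}, the second contributes at most $2^{-L}\sqrt2\,\theta\cdot4\sqrt{1+h}/p\le1/p$. This proves (c).
\end{proof}

\paragraph{The strategy.}
At step $t$, compute $v_t=\ev(c_t)$. By Lemma~\ref{lem:cascade}(a), this uses only choices and rounding errors that are already known. Let
\[
\pi_t=\tfrac12+\tfrac n2\bigl(v_t(f_1(x_t))-v_t(f_2(x_t))\bigr),
\]
and let $\hat\pi_t$ be the point of $[0,1]$ nearest to $\pi_t$. Take the first choice of $x_t$ with probability $\hat\pi_t$, and the second otherwise. The rounding error is
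\[
r_t=\mathbf 1[\text{first choice taken}]-\hat\pi_t .
\]
Call step $t$ \defn{clipped} if $\hat\pi_t\ne\pi_t$. Clipping has no effect on the arrays, which depend only on the sequence of operations.

\begin{lem}\label{lem:identity}
Suppose that no live clipped step has $b$ among its choices. Then the load of bin $b$ is at most $h+\ev(\Xi)_b$.
\end{lem}
\begin{proof}
By~\eqref{eq:rule}, the indicator vector of the bin used in step $t$ is
\[
A_{x_t}(u+v_t)+(r_t+\hat\pi_t-\pi_t)z_{x_t,t}
=u+\ev(\xi_t+c_t+x_t\odot_1c_t)+(\hat\pi_t-\pi_t)z_{x_t,t}.
\]
Sum coordinate $b$ over the at most $m$ live steps. The last term vanishes by hypothesis.
\end{proof}

\section{Achieving High-Probability Guarantees}\label{sec:prob}

It remains to show that an array of small norm is likely to have a small evaluation.

\begin{lem}\label{lem:moment}
Let $\gamma$ be a fixed sum of arrays of orders $1,\dots,L+1$, supported on words with distinct letters. Condition on the choices of at most two balls. Then every bin $b$ satisfies
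\[
\bigl(\E|n\ev(\gamma)_b|^q\bigr)^{1/q}\le\|\gamma\|_\theta .
\]
\end{lem}
\begin{proof}
By the triangle inequality and scaling, we may assume that $\gamma$ has a single order $k$ and $\|\gamma\|=1$. Let $W=\sum_s(nF_s(\gamma)_b)^2$. Once the choices of all balls are fixed, the vectors $F_s(\gamma)$ are constants, and $r_1,r_2,\dots$ are martingale differences bounded by $1$. Azuma's inequality therefore gives
\begin{equation}\label{eq:azuma}
\bigl(\E|n\ev(\gamma)_b|^q\bigr)^{1/q}\le O(\sqrt q)\,\bigl(\E W^{q/2}\bigr)^{1/q}.
\end{equation}
Expand $W^{q/2}$ as a sum over $q$ words $w_1,\dots,w_q$ and $q/2$ tags, with each tag shared by two words. Call a ball \defn{free} if we have not conditioned on its choices. If a free ball occurs exactly once among the $qk$ letters, then the term has mean zero.

\paragraph{Bounding one term.}
Suppose that a term contains $\ell$ distinct free balls. We claim that the product of its $q$ factors $n(Z_{y_1}\cdots Z_{y_{k-1}}z_{y_k,s})_b$ has expected absolute value at most $5^\ell(3n)^{qk-\ell}$.

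For any bin $a$, both the $\ell_1$ norm of row $a$ of $Z_y$ and the number $n|z_{y,s}(a)|$ are at most
\[
1+2n\cdot\mathbf 1\bigl[a\in\{f_1(y),f_2(y)\}\bigr].
\]
Replace all entries by their absolute values, and expand the product as a sum over $q$ walks starting at $b$. Read the letters one at a time, word by word. The weights of the partial walks depend only on the letters already read. At the first occurrence of a free ball, its choices are independent of these weights, so the expected total weight grows by a factor of at most $1+2n\cdot2/n=5$. At any other letter, it grows by a factor of at most $3n$. This proves the claim.

The bound does not depend on the tags. By Cauchy--Schwarz, the absolute values of the coefficients, summed over the tags, total at most $\prod_{a=1}^q|\gamma(w_a)|$.

\paragraph{Summing over one pattern.}
The \defn{pattern} of $(w_1,\dots,w_q)$ records which positions hold each conditioned ball, and partitions the other positions into $\ell$ blocks of equal letters. We need only consider patterns in which every block has at least two positions, no two in the same word. Then $\ell\le qk/2$, and there are at most $(2+qk/2)^{qk}\le(qk)^{qk}$ patterns.

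Fix a pattern, and let $\Sigma$ be the sum of $\prod_a|\gamma(w_a)|$ over all assignments of balls to its blocks. Draw an independent sample for each block, and keep only the assignments in which every block receives a ball from its sample. The restricted sum has mean $p^\ell\Sigma$. Let $Y_a$ be the sum of $|\gamma(w_a)|^2$ over the allowed assignments to the blocks that meet word $a$.

If each variable occurs in at least two of the nonnegative functions $\phi_a$, then $\sum\prod_a\phi_a\le\prod_a(\sum\phi_a^2)^{1/2}$, where each sum on the right is over the variables of $\phi_a$. To see this, sum out one variable at a time. Apply Cauchy--Schwarz to two factors containing it, and bound each other such factor by its $\ell_2$ norm in that variable. Together with H\"older's inequality, this gives
\[
p^\ell\Sigma\le\E\prod_aY_a^{1/2}\le\prod_a\bigl(\E Y_a^{q/2}\bigr)^{1/q}.
\]

We next bound these moments. The free positions of word $a$ have independent samples. Condition on fewer than $q$ given words being allowed. In a further word, each free position either repeats one of the fewer than $q$ letters forced at that position, or is allowed with probability $p$. There are at most $q^k$ ways to specify the repetitions. For each, let $I$ consist of the repeating positions and those holding conditioned balls. By Lemma~\ref{lem:norm}(c), the corresponding words contribute at most $p^{k+|I|}p^{k-|I|}=p^{2k}$ to the conditional mean of $Y_a$. So this conditional mean is at most $q^kp^{2k}$.

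Expanding $Y_a^{q/2}$ one factor at a time now gives $\E Y_a^{q/2}\le(q^kp^{2k})^{q/2}$. Hence $\Sigma\le q^{qk/2}p^{qk-\ell}$.

\paragraph{Summing over all patterns.}
Since $3np\le1$ and $\ell\le qk/2$, each pattern contributes at most
\[
q^{qk/2}\,5^\ell(3np)^{qk-\ell}\le(15qnp)^{qk/2}
\]
to $\E W^{q/2}$. By~\eqref{eq:azuma},
\[
\bigl(\E|n\ev(\gamma)_b|^q\bigr)^{1/q}\le O(\sqrt q)\bigl(qk\sqrt{15qnp}\bigr)^k\le\bigl(O(L^3)\sqrt{np}\bigr)^k .
\]
This is at most $\theta^k$ when $C_3$ is large enough.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. For all $m\ge n\ge1$ and $\delta\in(0,1/2]$, there is a two-choice strategy that never moves a ball and satisfies the following. For every fixed sequence of insertions, deletions, and reinsertions with at most $m$ balls present at once, every time, and every bin $b$,
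\[
\Pr\left[\text{load of }b>\frac mn+C\log^8\frac{m}{n\delta}\right]\le\delta .
\]
The bound also holds conditioned on the choices of any one ball.
\end{thm}
\begin{proof}
First consider sequences of at most $T$ operations. Fix the sequence and the time, and condition on the choices of a ball $x$. The live steps and all the arrays are then fixed.

By Lemmas~\ref{lem:cascade}(c) and~\ref{lem:moment} and Markov's inequality, with probability at least $1-2^{-q}$ we have
\[
\ev(\Xi)_b\le\frac{2L}{np}=O(L^8).
\]
Now take a live step $t$, and condition on the choices of $x_t$ as well. The step can be clipped only if $n|v_t(a)|>1/2$ for one of its two choices $a$. By Lemmas~\ref{lem:cascade}(b) and~\ref{lem:moment}, this has probability at most $2\cdot2^{-q}$. The expected number of live steps having $b$ as a choice is at most $2h+1$. So the hypothesis of Lemma~\ref{lem:identity} fails with probability at most $(4h+2)2^{-q}$.

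Thus the load of $b$ is at most $h+O(L^8)$, except with probability $(4h+3)2^{-2L}\le\delta$.

It remains to remove $T$, on which none of these bounds depend. A strategy is specified by the probability of taking the first choice after each finite history of operations, revealed choices, and decisions. With balls named in order of first appearance, there are countably many histories. By a diagonal argument, the strategies for $T=1,2,\dots$ have a subsequence that converges on every history. For a fixed sequence and time, the failure probability is a polynomial in finitely many of these probabilities. The limiting strategy therefore satisfies the bound at every time.
\end{proof}

Taking $\delta=1/\poly m$ and a union bound gives the following.

\begin{cor}
For every constant $c$, there is a two-choice strategy that never moves a ball and, with probability at least $1-m^{-c}$, keeps the maximum load at most $m/n+O_c(\log^8m)$ throughout any fixed window of $m^c$ operations.
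\end{cor}

\section{Reducing the Slack per Bin to $\polylog h$}\label{sec:iceberg}

We return to the setting of Iceberg hashing. Bins have a fixed capacity, and a key that does not fit goes to a backyard, where it stays until it is deleted.

We use the Iceberg Lemma~\cite[Lemma~1]{Iceberg} in the following form. For every constant $c$ there is a constant $a$ such that the following holds. Suppose that keys are hashed with one choice to $n'$ bins, that at most $m=h'n'$ keys are present at once, and that $2\le h'\le\polylog m$. Call a key \defn{exposed} if, just after its latest insertion, more than $h'+a\sqrt{h'\log h'}$ present keys hashed to its bin. Then at any fixed time at most $n'/(h')^c$ present keys are exposed, with probability $1-2^{-m/\polylog m}$.

\begin{thm}\label{thm:iceberg}
Let $c\ge1$ be a constant. Let $m=hn$, where $h$ is an integer dividing $n$ and $2\le h\le\polylog m$. There is a stable placement scheme for up to $m$ keys in which each key hashes to two of $n$ bins, and each bin has capacity $h+O(\log^8h)$. At any fixed time, its backyard holds at most $n/h^c$ keys with probability $1-2^{-m/\polylog m}$.
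\end{thm}
\begin{proof}
Divide the bins into $n/h$ groups of $h$ bins. Each key hashes to a random group, and to two random bins in that group. Apply the Iceberg Lemma to the groups, with $h'=h^2$, and send the exposed keys to the backyard. With the required probability, there are at most $n/h^{2c+1}$ of them. At all times, each group has at most $m'=\lfloor h^2+ah\sqrt{2\log h}\rfloor$ other keys.

Run Theorem~\ref{thm:main} independently on these keys in each group, with $\delta=1/(8m'h^c)$. Take its load bound, which is $h+O(\log^8h)$, as the capacity. If an insertion raises the load of the selected bin above the capacity, store the key in the backyard, but let the strategy go on counting it in that bin. No bin then stores more than its capacity.

Condition on the groups of all keys. Each group now sees a fixed sequence, and the groups are independent. Apply Theorem~\ref{thm:main} at the latest insertion of a present key, conditioned on that key's choices. The key was sent to the backyard with probability at most $2\delta$. So each group contributes at most $m'$ backyard keys, and at most $1/(4h^c)$ in expectation. By Hoeffding's inequality, the groups contribute at most $n/(2h^{c+1})$ keys, except with probability $\exp(-n/\poly h)$. The two contributions total at most $n/h^c$.
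\end{proof}

\begin{rmk}
The load factor in Theorem~\ref{thm:iceberg} is $1-O(h^{-1}\log^8h)$. It cannot be improved beyond $1-\Omega(1/h)$ by any stable scheme in which each of a new key's two bins is uniform and independent of the past.

Indeed, suppose that $n\ge20$, that the total capacity is at most $m+n/10$, and that the backyard always has expected size at most $n/10$. Insert $m$ keys, and then repeatedly replace the oldest key by a new one. Before each such insertion, the expected number of vacancies is at most $n/5+1$. The new key therefore finds room with probability at most $2/5+2/n\le1/2$. After $m$ replacements the backyard has expected size at least $m/2$, a contradiction.
\end{rmk}

\section{Other Related Work on Load Balancing}\label{sec:related}

If balls may be moved, the effects of past placements can be undone. Bucketed cuckoo hashing~\cite{DW} uses this freedom to pack bins tightly. Bender, Kuszmaul, Shi, and Silver~\cite{BKSS} give a history-independent two-choice allocation with constant overload and $O(\log\log h)$ expected moves per operation. Theorem~\ref{thm:main} shows that polylogarithmic overload requires no moves.

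The closest earlier work is that of Bansal and Kuszmaul~\cite{BK}. Besides their choice rule, we borrow the idea of analyzing a dynamic allocation through a conserved supply of tokens. In their proof, each insertion draws a uniformly random free stone, which requires the inserted ball's choices to be fresh. Our ledger divides a measure deterministically and never looks at those choices.

Several other ingredients have precedents. Reserving resources for requests that are about to become blocked comes from work on nonblocking networks and online matching in expanders~\cite{FFP,BZ}. Controlling an online process by comparison with a fixed subgaussian distribution appears in the self-balancing walk of Alweiss, Liu, and Sawhney~\cite{ALS}. Claim~\ref{clm:value} is a variant of the level-one inequality~\cite{Talagrand}. The moment calculation in Lemma~\ref{lem:moment} is in the spirit of Kim--Vu concentration~\cite{KV} and global hypercontractivity~\cite{KLLM}.

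Two questions remain open. The first is whether overload $O(\log m)$ is achievable, matching the bound of~\cite{BK} for balls that never return. The second is whether polylogarithmic overload is achievable by a strategy that is fast and stores little history.

\end{document}
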